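\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\Syn}{\operatorname{Syn}}

\title{Undeformable factors of Bernoulli shifts and hidden random orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every countable non-amenable group has a two-valued factor of a Bernoulli shift from which no non-trivial Bernoulli shift splits off as a direct factor. More generally, any factor of a Bernoulli shift can be enlarged, by a partition of arbitrarily small entropy, to one that cannot be continuously deformed by independent noise. The construction uses invariant random orders that the factor cannot see. We also exhibit, over $F_2\times\ZZ$, a finitely dependent process that is not a factor of a Bernoulli shift.
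\end{abstract}

\maketitle

Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a countable non-amenable group. Every non-trivial Bernoulli shift over $\Gamma$ has a non-trivial factor $Y$, generated by a partition into two sets, such that:
\begin{enumerate}
\item If $Y$ is isomorphic to $R\times V$ and $V$ is a Bernoulli shift, then $V$ is trivial.
\item There is no action $Y'$ for which $Y\times Y'$ is isomorphic to a Bernoulli shift.
\end{enumerate}
\end{thm}

Over an infinite amenable group, factors of Bernoulli shifts are Bernoulli \cite{Ornstein,OW}. Moreover, Austin's weak Pinsker theorem \cite{Austin} splits every free ergodic action into a Bernoulli shift and an action of arbitrarily small entropy. For general groups, Seward proved that positive entropy still produces a Bernoulli factor \cite{SewardSinai}. Alpeev, Meyerovitch and Ryu \cite{AMR} use this fact to pass from predictability to zero entropy, and they ask how much of their theory survives without amenability. Theorem \ref{thm:main} says that beyond amenable groups such a Bernoulli factor can never be expected to split off, even when the action is itself a factor of a Bernoulli shift.

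The closest earlier work is the following. Bowen \cite{BowenWP} disproved the weak Pinsker property for free groups of large rank. Austin, Bowen and Shriver \cite{ABS} found, over free products of finite cyclic groups, an action of completely positive entropy with no Bernoulli direct factor. Both proofs use the shattering of model spaces over random sofic approximations, and the action in \cite{ABS} is not even weakly contained in a Bernoulli shift. In another direction, Popa and Sasyk \cite{Popa06,PS} found non-Bernoulli factors of Bernoulli shifts over groups with property (T). Bowen asked whether free groups have such factors; see \cite[Section 7.1.1]{BowenSurvey} and \cite[Section 2]{Lyons}. Each of the two conclusions of Theorem \ref{thm:main} is stronger than being non-Bernoulli.

We deduce Theorem \ref{thm:main} from a rigidity statement. A \emph{deformation} of a measure preserving action $Y$ consists of a Bernoulli shift $V$ and factor maps
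\[
\pi_t:Y\times V\to Y,\qquad 0\le t\le 1,
\]
such that $\pi_0$ is the projection and $t\mapsto\pi_t^{-1}(A)$ is continuous in measure for every measurable $A\subset Y$. We call $Y$ \emph{undeformable} if every deformation has $\pi_t=\pi_0$ for all $t$. A non-trivial Bernoulli shift is deformed by resampling each coordinate with probability $t$. Popa's factors $G^\Gamma/G$, with $G$ compact abelian, are deformed by adding sparse noise.

\begin{thm}\label{thm:undeformable}
Let $\Gamma$ be a countable non-amenable group, let $Y_0$ be a factor of a Bernoulli shift over $\Gamma$, and let $\varepsilon>0$. Then $Y_0$ has a free extension $Y$ such that:
\begin{enumerate}
\item $Y$ is a factor of a Bernoulli shift.
\item $Y$ is generated by $Y_0$ and a partition of Shannon entropy less than $\varepsilon$.
\item $Y$ is undeformable.
\end{enumerate}
\end{thm}

One may take $Y_0$ to be Bernoulli. So adjoining a partition of tiny entropy to a Bernoulli shift can destroy all of its Bernoulli direct factors.

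The action $Y$ carries infinite chains of sparse systems of equations, in which the output of each system is an input of the previous one. Each system lives on an expander. Along a continuous path, a small change of its output therefore forces a much smaller change of its input, and by iteration nothing can move. To obtain $Y$ as a factor of a Bernoulli shift we must nevertheless solve all these equations. For this each expander is given a height function, which defines an invariant random partial order in the sense of \cite{AMR}. In that order almost all equations predict a new unknown from its past. The factor $Y$ records only differences of heights, so it cannot use the order.

Several ingredients are borrowed. Hiding a variable by passing to differences goes back to \cite{OW,Popa06}. Solving along heights at the cost of one layer is the idea of spatial coupling \cite{KRU}; finite height extensions also appear in \cite{OpenAI}. The codes follow \cite{AEL,SS}, the continuity argument is modelled on overlap gap arguments \cite{GS}, and deformations are in the spirit of Popa's malleability \cite{Popa07}.

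Section \ref{sec:findep} is independent of the rest. It contains a short deduction from Popa's cocycle superrigidity theorem concerning a question of Lyons on finitely dependent processes.

\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:findep}, $\Gamma$ is a countable non-amenable group unless stated otherwise. A \emph{system} is a measure preserving action of $\Gamma$ on a standard probability space. All measures are denoted by $\mu$, the normalized restriction to a set $B$ is $\mu_B$, and null sets are ignored. We identify factors with invariant $\sigma$-algebras, and we identify sets and functions with their lifts to extensions. An \emph{observable} is a measurable function $u$ with finitely many values, and $H(u)$ is its Shannon entropy. We write $[n]=\{1,\dots,n\}$.

The base of a Bernoulli shift may be any standard probability space. Countable products of Bernoulli shifts are Bernoulli shifts. If $V$ is a Bernoulli shift, the representation of $\Gamma$ on the mean zero functions $L^2_0(V)$ is contained in a multiple of the regular representation $\lambda$ (see \cite{KL}). The same then holds for all factors of $V$.

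A \emph{transfer} is a measurable bijection $\theta:A\to A'$ between subsets of a system that has the form $\theta(\omega)=g(\omega)\omega$ with $g(\omega)\in\Gamma$. Transfers preserve measure, and they lift to extensions by the same formula. In an ergodic system there is a transfer between any two sets of equal measure.

We quote two theorems.

\begin{thm}[Gaboriau--Lyons \cite{GL}, Bowen \cite{BowenGL}]\label{thm:GL}
Let $U$ be a non-trivial Bernoulli shift over $\Gamma$. Then $U$ factors onto every Bernoulli shift over $\Gamma$. Moreover, the free group $F_2$ has a free measure preserving action on $U$ whose orbits are contained in $\Gamma$-orbits.
\end{thm}

\begin{thm}[Seward \cite{SewardKrieger}]\label{thm:krieger}
An ergodic non-atomic system with a generating partition of Shannon entropy less than $\log 2$ has a generating partition into two sets.
\end{thm}

\begin{lem}\label{lem:spread}
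For all $\varepsilon,b>0$ there is a finite set $F\subset\Gamma$ with the following property. If $E$ is a subset of a factor of a Bernoulli shift and $\mu(E)\ge\varepsilon$, then
\[
\mu\{\omega:\ g\omega\notin E\text{ for all }g\in F\}\le b/2.
\]
\end{lem}

\begin{proof}
By non-amenability there is a finitely supported probability measure $\nu$ on $\Gamma$ with $\|\lambda(\nu)\|^2\le\varepsilon b/2$. Let $F$ be its support and let $N$ be the displayed set. Then
\[
0=\sum_g\nu(g)\langle 1_N,1_E\circ g\rangle\ge\mu(N)\mu(E)-\|\lambda(\nu)\|\sqrt{\mu(N)\mu(E)}.
\]
Hence $\mu(N)\mu(E)\le\varepsilon b/2$.
\end{proof}

\begin{lem}\label{lem:kesten}
Let $U$ be a non-trivial Bernoulli shift, let $A\subset U$ have positive measure, and let $d\ge2$. There are transfers $\theta_1,\dots,\theta_{2d}:A\to A$ with $\theta_{d+i}=\theta_i^{-1}$ such that for every Bernoulli shift $V$, the self-adjoint operator $Pf=\frac1{2d}\sum_i f\circ\theta_i$ on $L^2(A\times V)$ satisfies
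\[
\big\|Pf-\mathbb E[Pf\mid U]\big\|_2\le\sqrt{2/d}\,\|f\|_2.
\]
\end{lem}

\begin{proof}
Take the action of $F_2$ from Theorem \ref{thm:GL} and free generators $c_1,\dots,c_d$ of a subgroup of rank $d$. Let $\theta_i$ be the first return map of $c_i$ to $A$. At any point, a non-zero power of $\theta_i$ acts as a non-zero power of $c_i$. So $\theta_1,\dots,\theta_d$ generate a free action of $F_d$ on $A$.

The operator $P$ commutes with $\mathbb E[\,\cdot\mid U]$, so it suffices to bound its norm on $L^2(A;L^2_0(V))$. We may replace $L^2_0(V)$ by $\ell^2(\Gamma)$. Then $\theta_i(u)=g_i(u)u$ acts on $A\times\Gamma$ by $(u,h)\mapsto(\theta_iu,g_i(u)h)$. This action of $F_d$ is free and preserves the countable fibres of the map $(u,h)\mapsto h^{-1}u$. The representation on $L^2(A\times\Gamma)$ is therefore a direct integral of multiples of the regular representation of $F_d$. By Kesten's theorem \cite{Kesten}, $P$ has norm at most $\sqrt{2d-1}/d$ there.
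\end{proof}

\section{Samplers and hidden heights}\label{sec:samplers}

Fix the constants $\delta=1/100$ and $\eta=1/2000$.

Let $B$ be a set of positive measure in a free system $W$. An \emph{$n$-graph} on $B$ is a family of measurable maps $g_i:B\to\Gamma$ and $\ell_i:B\to[n]$, for $i\in[n]$, such that
\[
(\omega,i)\mapsto(r_i\omega,\ell_i(\omega)),\qquad\text{where } r_i\omega=g_i(\omega)\omega,
\]
is a bijection of $B\times[n]$. This is a measurable version of the rotation maps of \cite{RVW}. The bijection preserves the product of $\mu$ and counting measure. We call $D=(g_i,\ell_i)_{i\in[n]}$ the \emph{description} of the graph.

Being an $n$-graph is a condition on the values of $1_B$ and $D$ along orbits. So an $n$-graph lifts to every extension, and it descends to every free factor for which $B$ and $D$ are measurable. The operator $Mf=\frac1n\sum_i f\circ r_i$ is a contraction of $L^1(\mu_B)$.

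We say that the graph is a \emph{sampler for $W$} if, for every Bernoulli shift $V$ and all measurable $f,f':B\times V\to[0,1]$,
\begin{equation}\label{eq:sampler}
\Big|\int f\cdot Mf'\,d\mu_B-\int f\,d\mu_B\int f'\,d\mu_B\Big|\le\eta .
\end{equation}
This inequality passes to $L^1$ limits of $f$ and $f'$. A sampler for $W$ need not be a sampler for an extension of $W$, and the whole construction rests on this.

From now on $U=U_1\times U_2$, where $U_1$ and $U_2$ are non-trivial Bernoulli shifts. The next lemma gives samplers of one fixed degree on arbitrarily small sets. Lemma \ref{lem:kesten} says nothing about functions of the Bernoulli shift that defines the transfers, which is why we use two independent ones.

\begin{lem}\label{lem:base}
There is an integer $n$, divisible by $4$, such that for every integer $N\ge n$, every set $A\subset U$ of measure $1/N$ carries an $n$-graph that is a sampler for $U$.
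\end{lem}

\begin{proof}
Choose integers $d,q\ge2$ with $2\sqrt{2/d}+1/\sqrt q\le\eta$, and put $n=4d^2q$.

By Theorem \ref{thm:GL} there is a set $C\subset U_1$ of measure $q/N$ whose $\Gamma$-translates are independent. Split it into sets $C_1,\dots,C_q\subset U_1$ of measure $1/N$. Put $A_1=C_1$ and choose transfers $s_a:A_1\to C_a$ in $U_1$.

Split $U_2$ into $N$ sets of measure $1/N$, and let $A_2$ be one of them. Choose transfers $t_1,\dots,t_N$ in $U_2$ from $A_2$ onto the $N$ sets. Define $c:U_2\to A_2$ by $c(t_j\omega)=\omega$. Lift all these sets and maps to $U$.

For $\omega\in A_2$, let $\Theta(\omega)$ be the number of points of $C$ in the list $t_1\omega,\dots,t_N\omega$. Given the $U_2$ coordinate, $\Theta$ is binomial, with mean $q$ and variance at most $q$. If $t_j\omega$ is the $b$-th point of $C$ in this list and $b\le q$, put $\rho(t_j\omega)=(\omega,b)$. This defines $\rho$ on $C$ outside a set of $\mu_C$-measure
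\[
q^{-1}\,\mathbb E(\Theta-q)_+\le1/\sqrt q .
\]
The part of $A_2\times[q]$ not yet covered has the same measure as the remaining part of $C$. Since $U$ is ergodic, we can use transfers to extend $\rho$ to a measure preserving bijection
\[
\rho=(\rho_1,\rho_2):C\to A_2\times[q]
\]
with $\rho_1(\omega)\in\Gamma\omega$. By construction $\mu_C(\rho_1\ne c)\le1/\sqrt q$.

Let $\theta_i,P$ be given by Lemma \ref{lem:kesten} for $A_1\subset U_1$, and let $\theta'_j,P'$ be given by it for $A_2\subset U_2$. Let $I=[2d]\times[q]\times[2d]$, a set of size $n$. The map
\[
(\omega;\,i,a,j)\mapsto\big(\theta'_j\rho_1(s_a\theta_i\omega);\ i,\ \rho_2(s_a\theta_i\omega),\ j\big)
\]
is a composition of bijections, from $A_1\times I$ to $A_2\times I$. Identifying $A_1$ and $A_2$ with $A$ by transfers turns it into an $n$-graph on $A$.

To check \eqref{eq:sampler}, work in $U\times V$. Let $f$ and $f'$ be $[0,1]$-valued functions on $A_1$ and $A_2$ respectively. With normalized measures, we must estimate $\langle Pf,QP'f'\rangle$, where
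\[
Q\varphi=\frac1q\sum_a\varphi\circ\rho_1\circ s_a .
\]
Since $\rho$ preserves measure, $Q$ is a contraction from $L^2(\mu_{A_2})$ to $L^2(\mu_{A_1})$. Put $f_1=\mathbb E[Pf\mid U_1]$ and $f_2=\mathbb E[P'f'\mid U_2]$. These take values in $[0,1]$ and have the same means as $f$ and $f'$. Apply Lemma \ref{lem:kesten} with the Bernoulli shifts $U_2\times V$ and $U_1\times V$. It shows that $\langle Pf,QP'f'\rangle$ is within $2\sqrt{2/d}$ of
\[
\langle f_1,Qf_2\rangle=\int\hat f_1\cdot(f_2\circ\rho_1)\,d\mu_C,
\qquad\text{where }\hat f_1=f_1\circ s_a^{-1}\text{ on }C_a .
\]
Replacing $\rho_1$ by $c$ costs at most $1/\sqrt q$. The function $1_C\hat f_1$ depends only on $U_1$, and $f_2\circ c$ depends only on $U_2$. So the resulting integral equals $\int f\,d\mu_{A_1}\int f'\,d\mu_{A_2}$.
\end{proof}

We fix this $n$ for the rest of the paper. Let $Z$ be the Bernoulli shift with base $\RR/\ZZ$.

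\begin{lem}\label{lem:heights}
Let $N\ge n$ and $L\ge2$ be integers, and let $B\subset U$ have measure $b=1/N$. Let $S$ be the automorphism of $Z$ that adds $1/L$ to every coordinate. In the system $U\times Z$ there are an observable $y$, an $n$-graph on $B$ and a function $\tau:B\to\ZZ/L\ZZ$ such that:
\begin{enumerate}
\item[(a)] The observable $y$ is $S$-invariant and $H(y)\le H(1_B)+nb$. The description of the graph is measurable for the factor generated by $U$ and $y$.
\item[(b)] Every neighbour of a point of height $\tau$ has height $\tau-1$, and $\mu(\tau=0)=b/L$.
\item[(c)] For every Bernoulli shift $V$, inequality \eqref{eq:sampler} holds on $U\times Z\times V$ for all $S$-invariant $f$ and $f'$.
\end{enumerate}
\end{lem}

\begin{proof}
Split $B$ into $L$ sets of equal measure in $U$, and let $A$ be one of them. Choose transfers $t_j$ in $U$, indexed by $j\in\ZZ/L\ZZ$, from $A$ onto the $L$ sets. Let $(r_i,\ell_i)$ be a sampler for $U$ on $A$, as in Lemma \ref{lem:base}, and let $M$ be its operator.

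Let $z\in\ZZ/L\ZZ$ be the integer part of $L$ times the identity coordinate of $Z$. It is uniformly distributed, and $z\circ S=z+1$. Define $y=(y_i)_{i\in[n]}$ by
\[
y_i(\omega)=z(r_i\omega)-z(\omega)\quad\text{for }\omega\in A,\qquad y=0\quad\text{off }A .
\]
Then $y$ is $S$-invariant, and $H(y)\le H(1_A)+(b/L)\,n\log L\le H(1_B)+nb$. For $\omega\in A$ put
\[
\hat r_i(t_j\omega)=t_{j+y_i(\omega)-1}\,r_i\omega,\qquad
\hat\ell_i(t_j\omega)=\ell_i(\omega),\qquad
\tau(t_j\omega)=j-z(\omega).
\]
From $\hat r_i(t_j\omega)$ and $\hat\ell_i(t_j\omega)$ one recovers first $(\omega,i)$ and then $j$, and every pair in $B\times[n]$ arises. So $(\hat r_i,\hat\ell_i)$ is an $n$-graph on $B$. Properties (a) and (b) follow from the formulas.

For (c), note that $S$ commutes with $\Gamma$, with $t_j$ and with $\hat r_i$. If $\varphi$ is an $S$-invariant function on $B$ and $k\in\ZZ/L\ZZ$, then
\begin{equation}\label{eq:gauge}
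\int\varphi(t_{z(\omega)+k}\,\omega)\,d\mu_A(\omega)=\int\varphi\,d\mu_B .
\end{equation}
Indeed, substituting $S\omega$ for $\omega$ shows that the left side does not depend on $k$, and its average over $k$ is the right side.

Given $S$-invariant $f$ and $f'$, define functions on $A$ by
\[
\tilde f(\omega)=f(t_{z(\omega)}\omega),\qquad \tilde f'(\omega)=f'(t_{z(\omega)-1}\omega).
\]
Then $\tilde f'(r_i\omega)=f'(\hat r_it_{z(\omega)}\omega)$. Writing $\hat M$ for the operator of the new graph, we get
\[
(\tilde f\cdot M\tilde f')(\omega)=(f\cdot\hat Mf')(t_{z(\omega)}\omega).
\]
By \eqref{eq:gauge}, the three integrals in \eqref{eq:sampler} for $f,f'$ equal those for $\tilde f,\tilde f'$. The latter satisfy the inequality by Lemma \ref{lem:base}, applied with the Bernoulli shift $Z\times V$.
\end{proof}

\begin{remark}
Delete the edges that leave points of height $0$. By (b), the remaining edges generate an invariant random partial order on $\Gamma$. Inequality \eqref{eq:sampler} fails for functions of $\tau$ when $L$ is large. By (c), it holds for all functions that see only the differences $y$.
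\end{remark}

\section{Locking an observable}\label{sec:lock}

Let $\FF$ be a finite field with at least $n$ elements, and put $K=\FF^{n/4}$. Evaluation of polynomials of degree less than $n/2$ at $n$ distinct points gives a linear map $\Enc:K^2\to\FF^n$. A Vandermonde matrix gives a linear map $\Syn:\FF^n\to K$. Applying them to $s$ inputs in parallel, we obtain for every $s\ge1$ linear maps
\[
\Enc:K^{2s}\to(\FF^s)^n,\qquad\Syn:(\FF^s)^n\to K^s
\]
with the following properties.
\begin{itemize}
\item If $v\ne0$, then more than $n/2$ of the $n$ symbols of $\Enc(v)$ are non-zero.
\item If a word has at least one and at most $n/4$ non-zero symbols, then its image under $\Syn$ is non-zero.
\end{itemize}

Given an $n$-graph on $B$ and a $K^{2s}$-valued observable $u$, define a $K^s$-valued observable by
\[
\Lambda u(\omega)=\Syn\Big(\big(\Enc(u(r_i\omega))_{\ell_i(\omega)}\big)_{i\in[n]}\Big)\quad\text{for }\omega\in B,
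\qquad\Lambda u=0\quad\text{off }B .
\]
The operator $\Lambda$ is linear, reads $u$ only on $B$, and satisfies
\begin{equation}\label{eq:lip}
\mu(\Lambda u\ne0)\le n\,\mu(u\ne0).
\end{equation}

\begin{lem}\label{lem:expand}
Suppose the graph is a sampler for $W$, and let $V$ be a Bernoulli shift. If $e$ is a $K^{2s}$-valued observable on $W\times V$ with $\mu_B(e\ne0)=\delta$, then $\mu_B(\Lambda e\ne0)\ge1/5$.
\end{lem}

\begin{proof}
Let $q=M1_{\{e\ne0\}}$ and $N=\{q>2\delta\}\subset B$. By \eqref{eq:sampler},
\[
2\delta\,\mu_B(N)\le\int_Nq\,d\mu_B\le\delta\,\mu_B(N)+\eta .
\]
Hence $\delta\mu_B(N)\le\eta$ and $\int_Nq\,d\mu_B\le2\eta$.

Let $a(\omega)$ be the proportion of indices $i$ with $\Enc(e(r_i\omega))_{\ell_i(\omega)}\ne0$. Then $a\le q$. The bijection defining the graph preserves measure, so the property of $\Enc$ gives $\int a\,d\mu_B\ge\delta/2$. Since $a\le2\delta$ off $N$,
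\[
\mu_B(\{a>0\}\setminus N)\ge\frac{\delta/2-2\eta}{2\delta}=\frac15 .
\]
On this set $0<a\le1/4$, so $\Lambda e\ne0$ there.
\end{proof}

We now compress an arbitrary observable into a $K$-valued one. Fix an $n$-graph on $B$, a finite alphabet $R$ and an accuracy $\varepsilon>0$. Make the following choices.
\begin{itemize}
\item A finite set $\mathcal D$ of descriptions with $\mu_B(D\notin\mathcal D)\le\delta$. Let $D^\flat$ equal $D$ when $D\in\mathcal D$, and a symbol $*$ otherwise.
\item A finite set $F\subset\Gamma$ as in Lemma \ref{lem:spread}, for $\varepsilon$ and $b=\mu(B)$.
\item An integer $p\ge1$ and an injection $\iota:(\mathcal D\cup\{*\})\times R^F\to K^{2^p}\setminus\{0\}$.
\end{itemize}
For an $R$-valued observable $\zeta$, define
\[
u_0=\iota\big(D^\flat,(\zeta\circ g)_{g\in F}\big)\ \text{ on }B,\qquad u_0=0\ \text{ off }B,\qquad u_{j+1}=\Lambda u_j\ \text{ for }j<p .
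\]
Each step halves the dimension, so $h(\zeta):=u_p$ is $K$-valued. For a $K$-valued observable $w$, define the \emph{lock}
\begin{equation}\label{eq:lock}
\Phi(w,\zeta)=1_Bw+\Lambda\big(w,h(\zeta)\big).
\end{equation}
It vanishes off $B$ and depends on $w$ only through $1_Bw$. By \eqref{eq:lip},
\begin{equation}\label{eq:locklip}
\mu\big(\Phi(w,\zeta)\ne\Phi(w,\zeta')\big)\le n^{p+1}|F|\,\mu(\zeta\ne\zeta').
\end{equation}

\begin{lem}\label{lem:lock}
Let $W$ be a factor of a Bernoulli shift for which the graph is a sampler. Let $w$ and $\zeta$ be observables on $W$, and let $x=\Phi(w,\zeta)$.

Let $V$ be a Bernoulli shift, and let $\pi_t:W\times V\to W$, for $0\le t\le T$, be factor maps that are continuous in $t$ as in the definition of a deformation. Assume that $1_B$ and $D$ have the same lifts under $\pi_0$ as under the projection. Write
\[
\Delta_t(u)=\mu(u\circ\pi_t\ne u\circ\pi_0).
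\]
If $\Delta_t(x)\le\delta\mu(B)$ for all $t\le T$, then $\Delta_t(\zeta)<\varepsilon$ for all $t\le T$.
\end{lem}

\begin{proof}
Put $v_j=u_j$ for $j<p$ and $v_p=(w,u_p)$. The functions
\[
\beta_j(t)=\mu_B(v_j\circ\pi_t\ne v_j\circ\pi_0),\qquad0\le j\le p,
\]
are continuous and vanish at $0$. We claim that they all stay below $\delta$ on $[0,T]$. Otherwise there are $t\le T$ and $j$ such that $\beta_j(t)=\delta$ and $\beta_i(t)\le\delta$ for all $i$.

Let $G\subset B\times V$ be the set where $u_0\circ\pi_t=u_0\circ\pi_0$ and $D\in\mathcal D$. Then $\mu_B(G)\ge1-2\delta$. For $\omega\in G$, the points $\pi_t\omega$ and $\pi_0\omega$ both lie in $B$ and have the same description. By equivariance,
\[
(\Lambda v_j)\circ\pi_t-(\Lambda v_j)\circ\pi_0=\Lambda(v_j\circ\pi_t-v_j\circ\pi_0)\quad\text{on }G .
\]
By Lemma \ref{lem:expand}, this difference is non-zero on a subset of $G$ of $\mu_B$-measure at least $1/5-2\delta$.

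If $j<p$, then $\Lambda v_j$ is a component of $v_{j+1}$. Hence $\beta_{j+1}(t)\ge1/5-2\delta>\delta$, which is impossible. If $j=p$, recall that $x=w+\Lambda v_p$ on $B$, and that $w$ changes on a set of $\mu_B$-measure at most $\delta$. Hence $\Delta_t(x)\ge(1/5-3\delta)\mu(B)>\delta\mu(B)$, contrary to the assumption. This proves the claim.

Suppose now that $\Delta_t(\zeta)\ge\varepsilon$. Apply Lemma \ref{lem:spread} in $W\times V$ to the set where $\zeta\circ\pi_t\ne\zeta\circ\pi_0$. For at least half of the points $\omega\in B\times V$ there is $g\in F$ with $\zeta(g\pi_t\omega)\ne\zeta(g\pi_0\omega)$. At such points $u_0$ changes. So $\beta_0(t)\ge1/2$, contradicting the claim.
\end{proof}

\section{From locks to undeformable systems}\label{sec:chain}

The next proposition freezes a given factor by means of one infinite chain of locks.

\begin{prop}\label{prop:chain}
Let $X$ be the product of $U$ and a Bernoulli shift, let $\YY$ be a factor of $X$ containing $U$, and let $\varepsilon>0$. There are a Bernoulli shift $X'$, a factor $\YY'\supset\YY$ of $X\times X'$, and samplers $G_1,G_2,\dots$ for $\YY'$ such that:
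\begin{enumerate}
\item[(i)] $\YY'$ is generated by $\YY$ and countably many observables whose entropies sum to less than $\varepsilon$.
\item[(ii)] Every sampler for $\YY$ is a sampler for $\YY'$.
\item[(iii)] Let $W$ be a factor of a Bernoulli shift that extends $\YY'$ and for which all $G_k$ are samplers. Then every deformation of $W$ satisfies $\pi_t^{-1}(A)=\pi_0^{-1}(A)$ for all $t$ and all $A\in\YY$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X'=\prod_{k\ge1}(Z_k\times K^\Gamma)$, where each $Z_k$ is a copy of $Z$ and $K$ has the uniform measure. Let $\xi_k$ be the identity coordinate of the $k$-th copy of $K^\Gamma$, and let $\mathcal S$ be the factor $X\times\prod_kZ_k$.

Let $\alpha_1,\alpha_2,\dots$ be observables that generate $\YY$. Choose sets $B_k\subset U$ of measure $b_k=2^{-k}/N_0$, where $N_0\ge n$ is an integer so large that
\begin{equation}\label{eq:small}
\sum_k\big(3H(1_{B_k})+(n+2\log|K|)\,b_k\big)<\varepsilon .
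\end{equation}

\emph{Step 1: the locks.} We define maps $\Phi_k$ and constants $C_k\ge1$ recursively. At stage $k$ choose an integer
\[
L_k\ge2^kC_1\cdots C_{k-1}.
\]
Apply Lemma \ref{lem:heights} to $B_k$, $L_k$ and $Z_k$. This gives an automorphism $S_k$, an observable $y_k$, a graph $G_k$ with operator $\Lambda_k$, and a height $\tau_k$. For a $K$-valued observable $x$ put
\[
\zeta_k(x)=(1_{B_{k+1}}x,\ \alpha_1,\dots,\alpha_k,\ y_1,\dots,y_k).
\]
Let $h_k$ be the compression of Section \ref{sec:lock} for the graph $G_k$, the alphabet of $\zeta_k$, and the accuracy $\delta b_{k+1}$. Define
\[
\Phi_k(w,x)=1_{B_k}w+\Lambda_k\big(w,h_k(\zeta_k(x))\big).
\]
By \eqref{eq:locklip} there is $C_k\ge1$ such that, for all $w,x,x'$,
\begin{equation}\label{eq:Ck}
\mu\big(\Phi_k(w,x)\ne\Phi_k(w,x')\big)\le C_k\,\mu(x\ne x').
\end{equation}

\emph{Step 2: solving along the hidden order.} Let $B_k^+=\{\omega\in B_k:\tau_k(\omega)\ne0\}$. Define $w_k$ by the equation
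\begin{equation}\label{eq:solve}
w_k+1_{B_k^+}\,\Lambda_k\big(w_k,h_k(\zeta_k(\xi_{k+1}))\big)=\xi_k .
\end{equation}
There is a unique solution. Off $B_k^+$ the equation says $w_k=\xi_k$. On $B_k^+$, by Lemma \ref{lem:heights}(b), it determines $w_k$ successively at heights $1,2,\dots,L_k-1$. Comparing with the definition of $\Phi_k$ gives
\begin{equation}\label{eq:error}
\mu\big(\Phi_k(w_k,\xi_{k+1})\ne1_{B_k}\xi_k\big)\le\mu(\tau_k=0)\le1/L_k .
\end{equation}

Condition on $\mathcal S$ and on all translates of the $\xi_j$ with $j>k$. Then \eqref{eq:solve} relates $(w_k\circ g)_{g\in\Gamma}$ and $(\xi_k\circ g)_{g\in\Gamma}$ by a continuous affine bijection of the compact group $K^\Gamma$. Such a map preserves Haar measure. So $(w_k\circ g)_g$ is conditionally uniform, while the translates of $w_j$ for $j>k$ are determined by the conditioning. It follows that for every $J$:
\begin{equation}\label{eq:iid}
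(w_1,\dots,w_J,\xi_{J+1})\text{ generates a Bernoulli factor }\mathcal V_J\text{ independent of }\mathcal S .
\end{equation}

\emph{Step 3: passing to the limit.} Put $x^J_{J+1}=1_{B_{J+1}}\xi_{J+1}$, and $x^J_k=\Phi_k(w_k,x^J_{k+1})$ for $k=J,\dots,1$. By \eqref{eq:error}, $\mu(x_J^J\ne x_J^{J-1})\le1/L_J$. By \eqref{eq:Ck}, for $k\le J$,
\[
\mu(x_k^J\ne x_k^{J-1})\le C_k\cdots C_{J-1}/L_J\le2^{-J}.
\]
So $x^J_k$ converges almost everywhere, as $J\to\infty$, to an observable $x_k$ that vanishes off $B_k$. Using \eqref{eq:Ck} again,
\begin{equation}\label{eq:chain}
x_k=\Phi_k(w_k,x_{k+1})\qquad\text{for all }k\ge1 .
\end{equation}

Let $\YY'$ be generated by $\YY$ and by the observables $y_k$, $1_{B_k}w_k$ and $x_k$, for $k\ge1$. The last two vanish off $B_k$, so each has entropy at most $H(1_{B_k})+b_k\log|K|$. Now (i) follows from Lemma \ref{lem:heights}(a) and \eqref{eq:small}.

\emph{Step 4: the samplers.} Let $\mathcal F_J$ be the factor generated by $\YY$, by $y_1,\dots,y_J$ and by $\mathcal V_J$. Each $x_k^J$ is $\mathcal F_J$-measurable. Let $V$ be a Bernoulli shift. A $[0,1]$-valued function on $\YY'\times V$ can be approximated in $L^1$ by one that involves only finitely many of the generating observables, and in that one we can replace $x_k$ by $x_k^J$ with $J$ large. So it suffices to verify \eqref{eq:sampler} for functions on $\mathcal F_J\times V$, for all large $J$.

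By \eqref{eq:iid}, $\mathcal F_J$ is contained in the factor $\YY\times\prod_kZ_k\times\mathcal V_J$. This is the product of $\YY$ and a Bernoulli shift, which proves (ii).

Next fix $k$ and let $J\ge k$. By \eqref{eq:iid}, the factor $\mathcal S\times\mathcal V_J$ is the product of $U$, $Z_k$ and a Bernoulli shift. Let $S_k$ act on the $Z_k$ coordinate of this product. It fixes $X$, $\mathcal V_J$ and every $y_j$, so it fixes every $\mathcal F_J$-measurable function. Lemma \ref{lem:heights}(c) now shows that $G_k$ is a sampler for $\YY'$.

\emph{Step 5: proof of (iii).} Let $\mathcal A$ be the factor generated by $\YY$ and all the $y_k$. The sets $B_k$ and the descriptions of the graphs $G_k$ are $\mathcal A$-measurable. Let $(\pi_t)$ be a deformation of $W$. By continuity there is a largest $s\in[0,1]$ such that $\pi_t^{-1}$ agrees with $\pi_0^{-1}$ on $\mathcal A$ for all $t\le s$.

Suppose $s<1$, and define $\Delta_t$ as in Lemma \ref{lem:lock} for the path $t\mapsto\pi_{s+t}$. Choose $0<T\le1-s$ such that $\Delta_t(x_1)\le\delta b_1$ for all $t\le T$.

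Assume that $\Delta_t(x_k)\le\delta b_k$ for all $t\le T$. By \eqref{eq:chain} and Lemma \ref{lem:lock},
\[
\Delta_t\big(\zeta_k(x_{k+1})\big)<\delta b_{k+1}\qquad\text{for all }t\le T .
\]
Since $x_{k+1}$ is a component of $\zeta_k(x_{k+1})$, the assumption holds for $k+1$ with the same $T$. By induction the displayed inequality holds for every $k$.

For $k\ge j$, both $\alpha_j$ and $y_j$ are components of $\zeta_k(x_{k+1})$. Letting $k\to\infty$ gives $\Delta_t(\alpha_j)=\Delta_t(y_j)=0$ for all $j$ and all $t\le T$. By equivariance, $\pi_{s+t}^{-1}$ agrees with $\pi_s^{-1}$ on $\mathcal A$ for $t\le T$. This contradicts the maximality of $s$. So $s=1$.
\end{proof}

A chain freezes $\YY$, but the proposition does not say that it freezes its own variables $w_k$ and $x_k$. These are handled by the next chain.

\begin{proof}[Proof of Theorem \ref{thm:undeformable}]
Let $Y_0$ be a factor of the Bernoulli shift $X_0$. Take $U_1$ and $U_2$ with two-point bases of entropy less than $\varepsilon/4$ each. Start from the factor $\YY_1=U\times Y_0$ of $U\times X_0$.

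Apply Proposition \ref{prop:chain} repeatedly, with $2^{-i-1}\varepsilon$ in place of $\varepsilon$ at step $i$, and put $\YY_{i+1}=\YY_i'$. We obtain increasing factors $\YY_1\subset\YY_2\subset\cdots$ of a countable product of Bernoulli shifts. Let $Y$ be the factor they generate. It is free because it contains $U$.

By (i), $Y$ is generated by $Y_0$ and countably many observables whose entropies sum to less than $\varepsilon$. Their join is a countable partition of entropy less than $\varepsilon$.

The graphs built at step $i$ are samplers for $\YY_{i+1}$. By (ii) they are samplers for every later $\YY_j$, and by martingale convergence they are samplers for $Y$. So (iii) applies with $W=Y$. It shows that every deformation of $Y$ is constant on $\YY_i$. Since $i$ is arbitrary, $Y$ is undeformable.
\end{proof}

\section{Direct factors}\label{sec:direct}

\begin{prop}\label{prop:direct}
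Let $Y$ be undeformable, and let $Y'$ be a factor of a Bernoulli shift. Suppose that $Y\times Y'$ is identified with $R\times V$, where $V$ is a Bernoulli shift. Then the factor $Y$ is contained in the factor $R$.
\end{prop}

\begin{proof}
Write $V=\Omega^\Gamma$. Let $V_1$ be a Bernoulli shift that factors onto $Y'$, and let $V_2=(\Omega\times[0,1])^\Gamma$.

For $t\in[0,1]$ define a factor map $R\times V\times V_2\to R\times V$ as follows. Keep the $R$ coordinate. Replace the symbol of $V$ at $g$ by the $\Omega$-symbol of $V_2$ at $g$ whenever the $[0,1]$-label at $g$ is less than $t$. These maps are continuous in $t$, as one checks on cylinder sets.

Composing with $Y\times V_1\to Y\times Y'$ and with the projection to $Y$ gives a deformation $\pi_t:Y\times V_1\times V_2\to Y$. Hence $\pi_1=\pi_0$. In other words, the $Y$ coordinate does not change when the $V$ coordinate is replaced by an independent copy. So it is a function of the $R$ coordinate.
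\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:undeformable} with $Y_0$ trivial and $\varepsilon=\log2$. The resulting system $Y$ is free and ergodic. By Theorem \ref{thm:krieger} it has a generating partition into two sets. By Theorem \ref{thm:GL} it is a factor of every non-trivial Bernoulli shift.

If $Y=R\times V$, Proposition \ref{prop:direct} with $Y'$ trivial shows that $R$ is everything, so $V$ is trivial. If $Y\times Y'$ were Bernoulli, then $Y'$ would be a factor of a Bernoulli shift, and Proposition \ref{prop:direct} with $R$ trivial would force $Y$ to be trivial.
\end{proof}

\begin{cor}
A countably infinite group is amenable if and only if every non-trivial factor of a Bernoulli shift over it has a non-trivial Bernoulli direct factor.
\end{cor}

\begin{proof}
For amenable groups the factor is itself Bernoulli \cite{Ornstein,OW}. The converse is Theorem \ref{thm:main}.
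\end{proof}

If $\Gamma$ is sofic, the system $Y$ of Theorem \ref{thm:main} has completely positive sofic entropy, by Kerr's theorem \cite{Kerr}. So it also fails the weak Pinsker property in the usual sense, which is formulated in terms of entropy.

Undeformable systems also obey a strong cancellation law.

\begin{cor}
Let $Y$ and $Y'$ be undeformable, and let $V$ and $V'$ be Bernoulli shifts. Every isomorphism $Y\times V\to Y'\times V'$ carries the factor $Y$ onto the factor $Y'$. Moreover, every continuous path in the centralizer of $Y$ is constant.
\end{cor}

\begin{proof}
For the first statement, apply Proposition \ref{prop:direct} in both directions. For the second, translate the path so that it starts at the identity. It is then a deformation with trivial $V$.
\end{proof}

\begin{question}
Does every non-amenable group have a non-trivial factor of a Bernoulli shift with trivial centralizer?
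\end{question}

\section{Finitely dependent processes}\label{sec:findep}

A process $(Y_g)_{g\in\Gamma}$ is \emph{finitely dependent} if there is a finite set $F\subset\Gamma$ such that its restrictions to $A$ and $A'$ are independent whenever $AF\cap A'F=\emptyset$. Over amenable groups, invariant finitely dependent processes are factors of Bernoulli shifts. Lyons asked whether this remains true over non-amenable groups \cite[Section 2]{Lyons}. A twisted form of Popa's factor shows that it does not.

We use Popa's cocycle superrigidity theorem \cite{Popa07,Popa08} in the following form. Suppose that $\Gamma$ is infinite with property (T), or is the product of a non-amenable group and an infinite group. Then every measurable cocycle of the Bernoulli shift $[0,1]^\Gamma$ with values in a countable group is cohomologous to a homomorphism.

\begin{prop}
Let $\Gamma$ be a finitely generated group of one of these two kinds. Suppose it has a central extension $\tilde\Gamma$ by $\{1,\sigma\}\cong\ZZ/2\ZZ$ that does not split. Then there is an invariant, finite-valued, finitely dependent process on $\Gamma$ that is not a factor of a Bernoulli shift.
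\end{prop}

For example, let $\Gamma=\langle a,b\rangle\times\langle t\rangle=F_2\times\ZZ$. Take the extension in which the lifts of $a$ and $t$ have commutator $\sigma$, while those of $b$ and $t$ commute.

\begin{proof}
Let $\Omega$ be the set of functions $\omega:\tilde\Gamma\to\{\pm1\}$ with $\omega(\sigma g)=-\omega(g)$, equipped with the uniform measure. The group $\tilde\Gamma$ acts on $\Omega$ by left translation, and $\sigma$ acts as $-1$. Choose a finite generating set $S$ of $\Gamma$ and lifts $\tilde s$ of its elements. Put
\[
Y_g=\big(\omega(\tilde g)\,\omega(\tilde g\tilde s)\big)_{s\in S},
\]
which does not depend on the lift $\tilde g$ of $g$. The process is $\Gamma$-invariant, and it is finitely dependent with $F=S\cup\{1\}$. It determines $\omega$ up to sign, so it is isomorphic to $\Omega/\{\pm1\}$.

Suppose it is a factor of a Bernoulli shift, and hence of $V=[0,1]^\Gamma$. Lift the factor map to a measurable map $\varphi:V\to\Omega$. Let $c(g,v)$ be the unique lift of $g$ with $\varphi(gv)=c(g,v)\varphi(v)$. Then $c$ is a cocycle with values in $\tilde\Gamma$. By Popa's theorem,
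\[
c(g,v)=\beta(gv)\,\rho(g)\,\beta(v)^{-1}
\]
for a homomorphism $\rho:\Gamma\to\tilde\Gamma$ and a measurable map $\beta:V\to\tilde\Gamma$.

Projecting to $\Gamma$ gives $\bar\beta(gv)=g\,\bar\beta(v)\,\bar\rho(g)^{-1}$. Thus $\bar\beta$ is an equivariant map to a countable set, and it is constant because $V$ is weakly mixing. If $\gamma\in\tilde\Gamma$ lifts this constant, then $g\mapsto\gamma\rho(g)\gamma^{-1}$ splits the extension, a contradiction.
\end{proof}

Central extensions of free groups split, so this argument does not reach them.

\begin{question}
Is every finitely dependent process over $F_2$ a factor of a Bernoulli shift? Is every finite-range factor of a Bernoulli shift over $F_2$ isomorphic to a Bernoulli shift?
\end{question}

\end{document}
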